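\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\E}{{\mathbb E}}
\newcommand{\pr}{\operatorname{Prob}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}

\title{Poisson statistics in the multiplication table}
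\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11N25, Secondary 11K36, 11N36}

\begin{document}

\begin{abstract}
We study the spacings between consecutive distinct entries of the $N\times N$ multiplication table. We prove, unconditionally, that after division by the local mean spacing they become independent and exponentially distributed as $N\to\infty$. The proof shows that a correlation between nearby entries would make it possible to predict the small prime factors of many integers from very little data. Such a prediction is then ruled out by an upper bound sieve.
\end{abstract}

\maketitle

\section{Introduction}

Write out the $N\times N$ multiplication table, delete the repetitions, and list what remains as
$$
\cA=\{de:\ 1\le d,e\le N\}=\{a_1<a_2<\dots<a_M\}.
$$
In 1955 Erd\H os \cite{Erd} observed that $M=o(N^2)$, and in 2008 Ford \cite{Ford} proved that $M\asymp\delta N^2$, where
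$$
\delta=(\log N)^{-\vartheta}(\log\log N)^{-3/2},\qquad
\vartheta=1-\frac{1+\log\log2}{\log2}=0.086\ldots
$$
Green and Sawhney \cite{GS} have announced an asymptotic formula. So the average gap between entries tends to infinity. Are the gaps distributed like those of a random set?

Questions of this kind are well understood for periodic sets. Davenport \cite{Dav} treated the squares modulo a prime, Hooley \cite{Hoo} the reduced residues, and Kurlberg and Rudnick \cite{KR} the squares modulo a highly composite number. Granville and Kurlberg \cite{GK} found a general reason for the last two results: the Chinese remainder theorem turns many well distributed local conditions into a set with Poisson spacings. All of these proofs average over a complete period.

This is impossible when membership of $n$ in the set depends on primes as large as a power of $n$. Gallagher's Poisson law for the primes \cite{Gal}, and the analogue for sums of two squares due to Freiberg, Kurlberg and Rosenzweig \cite{FKR}, assume conjectures of Hardy--Littlewood type. Unconditionally, Matom\"aki and Radziwi\l\l\ \cite{MR,MR2} count the elements of a sparse multiplicative set in almost all intervals much longer than the mean gap. There has also been great progress on correlations of two multiplicative functions \cite{Tao,OAI,Walsh}. A spacing distribution, however, involves correlations of every order, and $\cA$ is not a multiplicative set.

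The table thins out towards $N^2$, so we compare each gap with the average gap nearby. Choose any integers $h=h(N)$ with $h\to\infty$ and $h=o(M)$, and put
$$
\Delta_j=\frac{a_{j+1}-a_j}{(a_{j+h}-a_j)/h}.
$$
Let $\pr_N(t_1,\dots,t_k)$ be the proportion of $j\le M-h-k$ such that $\Delta_{j+i}>t_i$ for $i=1,\dots,k$.

\begin{thm}\label{thm:main}
For any $k\ge1$ and $t_1,\dots,t_k\ge0$,
$$
\pr_N(t_1,\dots,t_k)\to e^{-(t_1+\dots+t_k)}\qquad\text{as }N\to\infty .
$$
\end{thm}

\begin{rem}
There is no averaging over $N$ and no exceptional set. The proof gives no useful rate of convergence.
\end{rem}

Here are two consequences that need no local normalization.

\begin{cor}\label{cor}
{\rm(i)} For $u>0$, the proportion of $j$ with $a_{j+2}-a_{j+1}>u(a_{j+1}-a_j)$ tends to $1/(1+u)$.

{\rm(ii)} The interval $[y,y+\psi(N)/\delta]$ contains an entry of the table for almost all $y\in[0,N^2]$ if and only if $\psi(N)\to\infty$.
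\end{cor}

For comparison with (ii), Chan \cite{Chan} showed that almost all intervals $[y,y+(\log y)^{5+\eps}]$ contain a product of two integers from $[\sqrt y/2,2\sqrt y]$.

We do not evaluate correlations directly. Suppose instead that the entries near a point give some information about whether there is an entry at that point. Then, for an entry $pu$, the cofactor $u$ can be guessed by looking near $p'u$ for other primes $p'$, and each new $p'$ improves the guess. Repeating this with larger and larger primes, we predict the small prime factors of $K$ integers in a short interval, gaining an arbitrarily large power of $K$ for each of them. We arrange that the prediction uses only $o(K)$ bits of data. On the other hand, the Chinese remainder theorem gives an upper bound for $K$-tuples which loses only a fixed power of $K$ for each integer. These two facts are incompatible.

Several ingredients come from earlier work. The random walk in section~\ref{sec:upper} is the one underlying Ford's theorem, and section~\ref{sec:MR} adapts the method of \cite{MR}. Bounding the information carried by divisibility by small primes is the idea of Tao's entropy decrement argument \cite{Tao}. Integers padded with many prime factors are used in OpenAI's weighted dilation graphs, described in \cite[\S1.2]{Walsh}, and Walsh also selects ranges in which an integer has exactly one prime factor. Our use of these devices involves no spectral estimates, which is why it is not limited to pairs.

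\section{Correlations}

Put $x=N^2$ and $Y=\delta x$. For a set $\cU$ of positive integers and a bounded interval $I$, define
$$
\nu_{\cU,I}(s)=\#\{n\in\cU:\ \log(n/x)\in s+I/Y\},\qquad
f_{\cU,I}(s)=\frac{e^{-s}\nu_{\cU,I}(s)}{|I|}.
$$
We usually omit $I$ from $f_{\cU,I}$. Each $n\in\cU$ contributes $(1+o(1))/(\delta n)$ to $\int f_\cU$, and
$$
f_{m\cU}(s)=f_\cU(s-\log m)/m .
$$
Let $f^\flat(s)$ be the average of $f$ over $[s,s+(\log x)^{-200}]$. We write $|\cdot|$ for Lebesgue measure.

In section~\ref{sec:upper} we define sets $\cA_B\subset\cA$ that contain nearly all entries when $B$ is large. Theorem~\ref{thm:main} will follow from the next result, which says that an entry is uncorrelated with its neighbours.

\begin{thm}\label{thm:corr}
Fix $A,B\ge1$, an interval $\cI\subset[-A,0]$, and disjoint bounded intervals $I_1,\dots,I_k$ with $k\ge2$. Then
$$
\int_\cI\big(f_{\cA_B,I_1}-f_{\cA_B,I_1}^\flat\big)\prod_{j=2}^k\nu_{\cA_B,I_j}\,ds\to0\qquad\text{as }N\to\infty.
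$$
\end{thm}

Implied constants may depend on $A$, $B$ and the intervals $I_j$. We always take $N$ large in terms of every fixed parameter.

We need two consequences of Ford's estimates for the number $H(X,y,z)$ of $n\le X$ with a divisor in $(y,z]$. An entry in $(X/2,X]$ has a divisor in $(X/2N,\sqrt X]$. Summing \cite[Corollary~2]{Ford} over dyadic ranges gives
\begin{equation}\label{eq:tail}
\#\{n\in\cA:\ n\le e^{-A}x\}\ll Ae^{-A}\delta x,
\end{equation}
with an absolute constant. Next, let $\cE(\eta)$ be the set of $n\le4x$ with a divisor in $[Ne^{-\eta},Ne^\eta]$. The first two cases of \cite[Theorem~1(v)]{Ford} give
\begin{equation}\label{eq:edge}
\#\cE(\eta)\ll\eta^{1/3}\delta x\qquad(1/\log x\le\eta\le1/4),
\end{equation}
since the exponent there satisfies $G(\beta)\ge\vartheta+\beta/2$. The following observation replaces multiplicativity. For primes $p,p'$ with $|\log(p/p')|\le\eta$,
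\begin{equation}\label{eq:swap}
pm\in\cA\ \text{ and }\ p'm\notin\cA\quad\Longrightarrow\quad pm,\ p'm\in\cE(\eta).
\end{equation}

\section{Upper bounds via the Chinese remainder theorem}\label{sec:upper}

\subsection{A majorant}
The \emph{level} of a prime $p$ is the least integer $t\ge1$ with $\log p\le e^t$. Let $R_t$ be the set of primes of level $t$, so that $\ell_t:=\sum_{p\in R_t}1/p=1+O(e^{-t})$. A \emph{random prime} of level $t$ equals $p\in R_t$ with probability $1/(p\ell_t)$.

Let $T$ be the least integer with $e^T\ge3\log x$. Let $\omega(n;a,b)$ count the distinct primes dividing $n$ with level in $(a,b]$, and define
$$
g_{a,b}(n)=\min_{a\le t\le b}\big(2^{\omega(n;t,b)}e^{t-b}\big)^{3/4},\qquad g=g_{0,T},
$$
where $t$ runs over integers. Note that $g_{a,b}(n)\le g_{a,b}(pn)\le2g_{a,b}(n)$.

Let $\bn=\prod p^{v_p}$ be a random integer composed of primes of level at most $T$, with independent exponents satisfying $\pr(v_p\ge j)=p^{-j}$. Conditioned on $d\mid\bn$, it has the law of $d\bn$. Hence, for $c_d\ge0$,
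\begin{equation}\label{eq:tilt}
\E\Big(g_{a,b}(\bn)\sum_{d\mid\bn}c_d\Big)\le\E g_{a,b}(\bn)\cdot\sum_d\frac{c_d2^{\omega(d)}}d .
\end{equation}
Suppose that $F\ge0$ satisfies $F(mn)\le\min(C^{\Omega(m)},C_\eps m^\eps)F(n)$ for coprime $m,n$ and all $\eps>0$. Nair and Tenenbaum \cite[Theorem~1]{NT} showed that then
\begin{equation}\label{eq:NT}
\sum_{X<n\le X+X'}F(n)\ll\frac{X'}{\log X}\sum_{n\le X}\frac{F(n)}n\ll X'\,\E F(\bn)
\end{equation}
for $\sqrt X\le X'\le X$, where in the last step we take $x^{1/10}\le X\le x^2$.

\begin{lem}\label{lem:walk}
We have $\E g_{a,b}(\bn)\ll e^{-\vartheta m}(1+m)^{-3/2}$, where $m=b-a$. In particular $\E g(\bn)\ll\delta$.
\end{lem}

\begin{proof}
The number of primes of level $t$ dividing $\bn$ is dominated by a Poisson variable of mean $1+O(e^{-t})$. At the cost of a bounded factor we may take all these means to be $1$. So we must bound $\E\exp(\frac34S_*)$, where $S_*=\min_{0\le j\le m}S_j$ and the walk $S_j$ has steps $(\log2)\,\mathrm{Poisson}(1)-1$.

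Tilt each step by the exponential weight with parameter $\kappa=0.528\ldots$, where $2^\kappa\log2=1$. The walk becomes centred, and the expectation becomes
$$
e^{-\vartheta m}\,\widetilde\E\exp\big((\tfrac34-\kappa)S_*-\kappa(S_m-S_*)\big).
$$
For a centred walk of finite variance and $u,v\ge0$, the probability that $S_*\ge-u$ and $S_m\le v-u$ is $\ll(1+u)(1+v)^2(1+m)^{-3/2}$; see \cite[Lemma~A.1]{AS}. Summing over integers $u,v$ gives the result.
\end{proof}

Put $\lambda_t(n)=\sum_{u\le t}e^u\sum_{p\in R_u}v_p(n)$. If $a$ is the part of $n$ composed of primes of level at most $t$, then $\log a\le\lambda_t(n)\le4\log a$. Let $\cT_B$ be the set of $n$ such that
$$
\omega(n;T-j,T)\le2B(j+1)\quad\text{and}\quad\lambda_{T-j}(n)\le e^{2B+T-j/2}
$$
for all integers $0\le j\le T/20$. This set is closed under taking divisors. Define
$$
\cS_B=\{n\in\cT_B:\ g(n)\ge e^{-B}\},\qquad\cA_B=\cA\cap\cS_B .
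$$

\begin{lem}\label{lem:trunc}
The number of $n\in\cA\setminus\cA_B$ with $n>e^{-A}x$ is $O_A(e^{-B/3}\delta x)$, uniformly in $B$.
\end{lem}

\begin{proof}
We may assume that $B$ is large. By \eqref{eq:tilt}, \eqref{eq:NT} and Lemma~\ref{lem:walk}, summing over $e^{-A}x<n\le x$,
$$
\sum g(n)e^{\omega(n;T-j,T)}\ll e^{O(j)}\delta x,\qquad\sum g(n)\big(1+e^{-t}\lambda_t(n)\big)\ll\delta x .
$$
So there are $O(e^{-B}\delta x)$ such $n\notin\cT_B$ with $g(n)\ge e^{-B}$.

Now let $n\in\cA$ with $g(n)<e^{-B}$, and let $t$ attain the minimum defining $g(n)$. Then $j=T-t>4B/3$. Write $n=ab$, where $a$ is composed of primes of level at most $t$ and $b$ of the others. If $a>\sqrt N$ then $g(n)e^{-t}\lambda_t(n)\gg e^{-3j/4}e^j$. Summing over $j$, this case gives $O(e^{-B/3}\delta x)$ integers.

Suppose that $a\le\sqrt N$. Put $w(m)=2^{-\omega(m)}e^{T-t}g_{t,T}(m)$ if $m$ has no prime factor of level at most $t$, and $w(m)=0$ otherwise. Then $w(pm)\le w(m)$. By the choice of $t$ we have $g_{0,t}(a)=1$ and $w(b)=g(n)^{-1/3}>e^{B/3}$. Moreover $b=d_1d_2$ with $e^{-A}N/a\le d_1,d_2\le N$. For given $a$, such pairs lie in $O(\log2a)$ dyadic boxes of area $O(x/a)$. Applying \eqref{eq:NT} in each variable, the sum of $w(d_1d_2)$ over a box is
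$$
\ll\frac xa\,\E w(\bn\bn')\ll\frac xa\,e^{-T}\,\E\big(\tau(\bn)w(\bn)\big)\ll\frac xa\,e^{-2t}\,\E g_{t,T}(\bn).
$$
Here $\bn'$ is an independent copy of $\bn$, $\tau$ is the divisor function, and we applied \eqref{eq:tilt} to $\tau2^{-\omega}$. Also $\sum_ag_{0,t}(a)(\log2a)/a\ll e^{2t}\E g_{0,t}(\bn)$ by \eqref{eq:tilt}. Thus this case gives
$$
\ll e^{-B/3}x\sum_{t\le T}\E g_{0,t}(\bn)\,\E g_{t,T}(\bn)\ll e^{-B/3}\delta x
$$
integers, by Lemma~\ref{lem:walk}.
\end{proof}

\subsection{Counting tuples}
The dependence on $K$ in the next lemma is essential.

\begin{lem}\label{lem:sieve}
Fix positive integers $K,M_1,\dots,M_K$. Fix a function $\phi(u_1,\dots,u_K)\in[0,1]$ that depends only on the values $\min(v_p(u_i),2)$ for finitely many $p$. Let $N\le X\le x^2$, $X^{9/10}\le X'\le X$ and $(\log N)^{1/20}\le H_i\le\log N$. Then, for large $N$,
$$
\sum\phi(u_1,\dots,u_K)\prod_ig(u_i)\le(2K)^{CK}\,\frac{X'H_2\cdots H_K}{M_1\cdots M_K}\,\E\Big(\phi(\bn_1,\dots,\bn_K)\prod_ig(\bn_i)\Big).
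$$
The sum is over $u_i\in\cT_B$ such that the $n_i=M_iu_i$ are distinct, $X<n_1\le X+X'$ and $|n_i-n_1|\le H_i$ for $i\ge2$. The $\bn_i$ are independent copies of $\bn$, and $C$ depends only on $B$.
\end{lem}

\begin{proof}
Choose $j\ll\log2K$ so that $P=\exp(e^{T-j})\le X^{1/(200K)}$, and so that the $P$-smooth part of every $u\in\cT_B$ is at most $X^{1/(10K)}$. Replace each $g(u_i)$ by the value of $g$ at the $P$-smooth part of $u_i$. This costs a factor $2^{2B(j+1)K}=(2K)^{O(K)}$.

Let $w$ be a constant, large in terms of $K$, the $M_i$ and $\phi$. Choose a fixed modulus $q$, composed of primes up to $w$, such that $n_i\bmod q$ determines whether $M_i\mid n_i$, and if so determines $\min(v_p(u_i),2)$ for all $p\le w$. Write $n_i=n+h_i$ with $h_1=0$, and fix the $h_i$ and $n\bmod q$.

Fix also the part $a_i\le X^{1/(10K)}$ of each $n+h_i$ composed of primes in $(w,P]$. Then $n$ lies in certain classes modulo $q(a_1\cdots a_K)^2\le qX^{1/5}$, and avoids at most $K$ classes modulo each remaining prime in $(w,P]$. We apply the fundamental lemma of the sieve \cite[Lemma~6.8]{FI} in dimension $K$, with level $X^{1/2}\ge P^{100K}$. It shows that the number of such $n$ is at most $2X'$ times the density given by the Chinese remainder theorem. So, losing a factor $2$, we may treat $n$ as uniform and independent in the rings $\mathbb Z_p$ for $w<p\le P$.

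Let $\Delta=\prod_{i<i'}(h_i-h_{i'})$. Ignoring a prime $p\mid\Delta$ in the arguments of $g$ costs a factor at most $1+K2^K/p$. For $p\nmid\Delta$, consider the law of the set $\{i:p\mid n+h_i\}$. Its density with respect to the law of $\{i:p\mid\bn_i\}$ is at most $1$ at the empty set, at most $1+2K/p$ at singletons, and $0$ elsewhere. We may therefore make the $K$ integers independent at these primes if we insert the weights $\prod_{p\mid\bn_i,\,p>w}(1+2K/p)$. As in \eqref{eq:tilt}, each weight costs at most $\prod_{p>w}(1+4K/p^2)\le2$. Restoring the ignored primes to $\bn_i$ only increases $g$.

It remains to sum over the $h_i$, with the weight $\prod_{p\mid\Delta,\,p>w}(1+K2^K/p)$. This weight is at most
$$
1+\sum_{i<i'}\Big(\prod_{p\mid h_i-h_{i'},\ p>w}\big(1+O_K(1/p)\big)-1\Big).
$$
On expanding the products we see that its mean over each class modulo $q$ is at most $2$, for large $w$ and $N$. The residues of $n_1,\dots,n_K$ modulo $q$ are now uniform and independent, and the lemma follows.
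\end{proof}

Let $\cJ$ be a fixed interval of length at most $1$, and let $y\in\cJ$. The lemma gives
\begin{equation}\label{eq:sieve}
\int_\cJ\sum\phi\prod_ig(u_i)\,ds\le(2K)^{CK}\frac{|\cJ|\,e^{Ky}}{M_1\cdots M_K}\,\delta^{-K}\,\E\Big(\phi\prod_ig(\bn_i)\Big).
\end{equation}
Here the sum is over $u_i\in\cT_B$ with the $M_iu_i$ distinct and $\log(M_iu_i/x)\in s+I/Y$, and $C$ depends on $B$ and $I$. In particular all moments of $\nu_{\cS_B,I}$ on $[-A,0]$ are bounded.

Call a set $\cC$ \emph{stable} if $pm\in\cC\Leftrightarrow p'm\in\cC$ whenever $p,p'$ are primes of the same level not dividing $m$. Thus $\cS_B$ is stable. Call $\cU$ \emph{$\Gamma$-admissible} if $\cU=\cC$ or $\cU=\cC\cap\cA$, where $\cC\subset\cT_B$ is stable and $g\ge1/\Gamma$ on $\cC$. For such a set, $f_\cU^\flat\ll\Gamma$ on every fixed interval, by Lemma~\ref{lem:sieve}.

\section{Averaging over dilations by primes}\label{sec:MR}

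In this section $\cU$ is $\Gamma$-admissible, $f=f_\cU$, and $\cJ$ is a fixed interval. If $\cU=\cC\cap\cA$ we assume that $\cJ\subset[-A,1]$. Put $\cU'=\{n\in\cU:\log(n/x)\in\cJ\}$.

\subsection{Extracting a prime factor}
Let $L\le(\log x)^{9/10}$ be large and let $1/L\le\eta\le1/4$. Take the levels $t$ with $L^{3/4}\le e^{t-1}$ and $e^t\le L$. Cut each of them into \emph{blocks} of primes, in which $\log p$ ranges over an interval of length between $\eta/2$ and $\eta$. List the blocks in increasing order as $\cQ_1,\cQ_2,\dots$, and put $p_v=\min\cQ_v$.

\begin{lem}\label{lem:factor}
Let $|\cJ|\le1$. There are sets $\cU_v$ such that the products $pm$ with $p\in\cQ_v$ and $m\in\cU_v$, for all $v$, are distinct and lie in $\cC$. The symmetric difference $\cZ$ between the set of these products and $\cU'$ satisfies
$$
\sum_{n\in\cZ}\frac1{\delta n}\ll\Gamma\big(\eta^{1/3}+L^{-1/4}\big).
$$
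\end{lem}

\begin{proof}
Let $\cU_v$ consist of the $m$ with $p_vm\in\cU'$ that have no prime factor in $\cQ_1\cup\dots\cup\cQ_v$. The first assertion is clear. By stability and \eqref{eq:swap}, each $n\in\cZ$ has one of four properties: it has no prime factor in any block; it is divisible by $pp'$ with $p,p'$ in the same block; $\log(n/x)$ is within $\eta$ of an end of $\cJ$; or $\cU=\cC\cap\cA$ and $n\in\cE(\eta)$.

For the first three we use $1\le\Gamma g(n)$ and \eqref{eq:NT}. They contribute $O(\Gamma L^{-1/4})$, $O(\Gamma\eta)$ and $O(\Gamma\eta)$ respectively. Here the first bound holds because removing primes does not increase $g$, and the second because $\sum_{p\in\cQ_v}1/p\ll\eta/\log p_v$. The fourth contributes $O(\eta^{1/3})$ by \eqref{eq:edge}.
\end{proof}

\begin{lem}\label{lem:reg}
Let $|\cJ|\le1$ and fix a small $\kappa>0$. For large $N$ and $|y|\le\kappa$,
$$
\int_\cJ|f^\flat(s+y)-f^\flat(s)|\,ds\ll\Gamma\kappa^{1/4}.
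$$
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:factor} with $L=(\log x)^{9/10}$ and $\eta=\kappa^{3/4}$. Up to an acceptable error in $L^1$, we may replace $f^\flat$ by $\sum_v\pi_v^\flat*f_{\cU_v}$, where $\pi_v$ has mass $1/p$ at $\log p$ for each $p\in\cQ_v$. By the prime number theorem with its classical error term, $\pi_v^\flat$ is, up to a relative error $o(1)$ in $L^1$, a multiple of the indicator of an interval of length $\asymp\eta$. A shift by $y$ therefore changes it by a relative amount $O(\kappa/\eta)$. Since the total mass is $O(\Gamma)$, the result follows.
\end{proof}

\subsection{A Matom\"aki--Radziwi\l\l\ estimate}

\begin{prop}\label{prop:MR}
Let $c=10^{-5}$. Fix a large level $t$, put $P=\exp(e^{t-1})$, and let $p$ be a random prime of level $t$. If $\Gamma\le P^c$ and $\cJ\subset[-c\log P,1]$, then for large $N$ and either sign,
$$
\int_{\mathbb R}\Big|\E_p\big((f-f^\flat)1_\cJ\big)(s\pm\log p)\Big|\,ds\le P^{-c}.
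$$
\end{prop}

\begin{proof}
We begin with a mean value estimate. Let $N\le X\le x^2$, and let $b(n)$ be supported on those $n\in\cT_{B+1}\cap(X,2X]$ with $g(n)\ge1/(2\Gamma)$. Then
\begin{equation}\label{eq:mvt}
\int_{-\Xi}^{\Xi}\Big|\sum\frac{b(n)}{\delta n^{1+i\xi}}\Big|^2d\xi\ll\Gamma^2\Big(1+\frac\Xi{\delta X}\Big)\Big(\frac1{\delta X}\sum|b(n)|^4\Big)^{1/2}.
\end{equation}
Indeed, by the usual Fej\'er kernel majorant, the integral over any interval of length $\delta X$ is $\ll(\delta X)^{-1}\sum|b(n)|^2r(n)$. Here $r(n)$ counts the elements of the support within $3/\delta$ of $n$. Lemma~\ref{lem:sieve} with $K\le3$ gives $\sum r(n)^2\ll\Gamma^3\delta X$, summed over the support, and the Cauchy--Schwarz inequality gives \eqref{eq:mvt}.

It suffices to prove the bound $P^{-2c}$ when $|\cJ|\le1$. With an error $o(1)$ we replace $(f-f^\flat)1_\cJ$ by $f_{\cU'}-f_{\cU'}^\flat$. The integrand is supported on an interval of length $O(\log P)$. Put $F(\xi)=\delta^{-1}\sum_{n\in\cU'}n^{-1-i\xi}$. By Cauchy--Schwarz and Plancherel, it is enough to show that
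\begin{equation}\label{eq:goal}
\int|\E p^{i\xi}|^2|F(\xi)|^2\min\Big(\frac{|\xi|}{(\log x)^{200}},1,\frac Y{|\xi|}\Big)^2d\xi\ll P^{-40c}.
\end{equation}
The range $|\xi|\le(\log x)^{100}$ contributes $o(1)$. Put $\Xi=YP^{50c}$. By \eqref{eq:mvt} the range $|\xi|>\Xi$ contributes $O(P^{-46c})$, and $\int_{-\Xi}^\Xi|F|^2\ll\Theta:=P^{54c}$. From now on $(\log x)^{100}<|\xi|\le\Xi$.

Choose $L_1,\dots,L_m$ with $L_m=(\log x)^{9/10}$, $L_{j}=L_{j-1}^2$ and $P^{1/100}\le L_1<P^{1/50}$. The blocks of \emph{stage} $j\ge1$ are those of Lemma~\ref{lem:factor} with $L=L_j$ and $\eta=1/L_j$. There are $O(L_j^2)$ of them. The blocks of stage $0$ are the dyadic pieces of $R_t$. Put $Q_v(\xi)=\sum_{p\in\cQ_v}p^{-1-i\xi}$. For each $j\ge1$, Lemma~\ref{lem:factor} and \eqref{eq:mvt} give
$$
F=\sum_{v\text{ of stage }j}Q_vF_v+Z_j,\qquad\int_{-\Xi}^\Xi|Z_j|^2\ll\Theta L_j^{-1/8},
$$
where $F_v(\xi)=\delta^{-1}\sum_{n\in\cU_v}n^{-1-i\xi}$. Note that $\sum_j\Theta L_j^{-1/8}\ll P^{-70c}$.

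Let $\alpha_0=1/10$ and $\alpha_j=1/5-1/\log L_j$. Let $E_j$ be the set of $\xi$ with $|Q_v(\xi)|>p_v^{-\alpha_j}$ for some block $v$ of stage $j$. We split the integral into three parts.

\smallskip\noindent\emph{Outside $E_0$:} Here $|\E p^{i\xi}|\ll P^{-1/10}\log P$, which is more than enough.

\smallskip\noindent\emph{On $E_{j-1}\setminus E_j$, with $1\le j<m$:} The integral of $|\sum_vQ_vF_v|^2$ is at most
$$
L_j^{O(1)}\max_{v,w}\ p_v^{-2\alpha_j}p_w^{2\alpha_{j-1}K}\int_{-\Xi}^\Xi|Q_w^KF_v|^2,\qquad K=\Big\lceil\frac{\log p_v}{\log p_w}\Big\rceil,
$$
where $v$ has stage $j$ and $w$ has stage $j-1$. The coefficients of $Q_w^KF_v$ are supported on $O(K)$ dyadic ranges of integers $\gg xP^{-c}$. These integers satisfy $g\ge1/(2\Gamma)$. They lie in $\cT_{B+1}$, because we have multiplied an element of $\cT_B$ by a number at most $\exp(3L_m)$.

The coefficients satisfy $b(n)\le K!\,\tau_w(n)$, where $\tau_w$ counts the divisors composed of primes in $\cQ_w$. By \eqref{eq:tilt} and \eqref{eq:NT}, the mean of $g\tau_w^4$ is $O(\delta)$. So \eqref{eq:mvt} bounds the last integral by $O(K^2K!^2\Theta)$.

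Now $K!^2\le p_v^{4\log L_j/\log p_w}\le p_v^{\alpha_j-\alpha_{j-1}}$. For $j=1$ this holds since $L_1<P^{1/50}$. For $j>1$ it holds since $\log p_w\ge L_j^{3/8}$ and $\alpha_j-\alpha_{j-1}=1/\log L_j$. Finally $p_w^K\le p_vp_w$, $\log p_w\le L_j^{1/2}$ and $\log p_v\ge L_j^{3/4}$. So the total is
$$
\ll\Theta L_j^{O(1)}\exp\big(L_j^{1/2}-L_j^{3/4}/\log L_j\big)\ll\Theta/L_j .
$$

\smallskip\noindent\emph{On $E_{m-1}$:} We use three standard estimates. First, the number of $1$-spaced points in $[-x,x]$ at which $|Q_w|\ge1/V$ is
$$
\ll V^2x^{2(\log V+\log\log x)/\log p_w};
$$
see \cite[Lemma~8]{MR}. So $E_{m-1}$ meets at most $x^{2/5+o(1)}$ unit intervals. Second, for $R$ such points, Hal\'asz's inequality \cite[Lemma~9]{MR} states that
$$
\sum_\xi\Big|\sum_{n\le X}c_nn^{-i\xi}\Big|^2\ll(X+R\sqrt x)(\log x)\sum|c_n|^2 .
$$
So $\int_{E_{m-1}}|F_v|^2\ll(\log x)^2$ for $v$ of stage $m$. Third, such $v$ have $\log p_v\ge(\log x)^{0.675}$, so the Vinogradov--Korobov zero-free region gives $Q_v(\xi)\ll(\log x)^{-50}$ in our range (see \cite[Lemma~2]{MRn}). Hence $\int_{E_{m-1}}|\sum_vQ_vF_v|^2=o(1)$, and \eqref{eq:goal} follows.
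\end{proof}

\section{Proof of Theorem~\ref{thm:corr}}

Suppose that the integral in Theorem~\ref{thm:corr} is bounded away from zero for infinitely many $N$. We shall choose parameters in the order
$$
c_0,\quad\eps,\quad\eta,\quad c_1,\quad\tau,\quad c_2,\quad J,\quad t_0,\quad N,
$$
each in terms of the earlier ones. Of these, $\tau,J,t_0,N$ are large and the rest are small. Implied constants are independent of these parameters unless we indicate otherwise. Put $\Lambda=e^{t_0}$. All functions $f_\cU$ in this section are formed with $I=I_1$.

\subsection{Prescribing some prime factors}
Say that $n$ has \emph{type $j$} at level $t$ if it has exactly $j$ prime factors in $R_t$, all of them simple. A \emph{cell} is a set $\cC$ of integers defined by conditions on the types at certain fixed levels. Cells are stable. Put $\mu(\cC)=\delta^{-1}\E(g1_\cC)(\bn)$. By Lemma~\ref{lem:sieve}, $f^\flat_{\cS_B\cap\cC}\ll\mu(\cC)$ on every fixed interval.

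Weight the law of $\bn$ by $g$. Each new prime multiplies $g$ by a number in $[1,2]$. Hence, for large $t$, the weighted probability of type $j$ at level $t$ is $\gg_j1$, whatever happens at the other levels.

\smallskip\noindent\emph{The neighbours.}
Partition the integers into cells by recording, for each level in $(t_0/100,t_0/100+B_1]$, whether the type is $0$, $40$, or neither. Expand the integral accordingly. Call a tuple of cells $(\cC_1,\dots,\cC_k)$ good if, at one of these levels, $\cC_1$ has type $0$ and all the others have type $40$. By \eqref{eq:sieve} and the preceding paragraph, the tuples that are not good contribute an amount exponentially small in $B_1$. So we may fix $B_1=O(1)$ such that some good tuple contributes $\gg1$ in absolute value. Fix this tuple, and let $t'$ be the level in question.

Let $\cP$ be the set of products of $40$ distinct primes of level $t'$. For $j\ge2$ we have $\cS_B\cap\cC_j=\cP\cdot\cW_j$, where $\cW_j$ is $O(1)$-admissible and its elements have no prime factor of level $t'$.

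We want to decide whether $au\in\cA$, for $a\in\cP$ and $u\in\cW_j$, from little information about $u$. Put $\eta'=e^{-t'}$. The \emph{record} of $u$ is the set of pairs
$$
\big(\lceil\log(d_1/N)/\eta'\rceil,\ \lceil\log(d_2/N)/\eta'\rceil\big)
$$
for the factorizations $u=d_1d_2$ with $N\exp(-e^{2t'})\le d_1,d_2\le N$. There are at most $2^\Lambda$ possible records. We \emph{keep} $au$ if $a=b_1b_2$ and the record contains a pair $(i_1,i_2)$ with $\log b_1+i_1\eta'\le0$ and $\log b_2+i_2\eta'\le0$. Kept numbers lie in $\cA$. Conversely, an entry $au>e^{-A-1}x$ that is not kept lies in $\cE(\eta')$.

Let $G(s)$ be the product over $j\ge2$ of the number of kept $au\in\cP\cdot\cW_j$ with $\log(au/x)\in s+I_j/Y$. By \eqref{eq:edge}, \eqref{eq:sieve} and Cauchy--Schwarz, restricting to kept numbers changes our integral by $O(\eta'^{1/6})$. Thus, with $F=f_{\cA_B\cap\cC_1}$,
$$
\Big|\int_\cI(F-F^\flat)G\Big|\gg1,\qquad\int_\cI(F+F^\flat)G^2\ll1,\qquad\int_\cI(F-F^\flat)=o(1).
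$$
Write $G=\int_0^\infty1_{G>\lambda}\,d\lambda$. By the second estimate, only bounded $\lambda$ matter. So there is a set $\cG\subset\cI$, of the form $\{G>\lambda\}$ or $\{G\le\lambda\}$, with $\int_\cG(F-F^\flat)\gg1$.

\smallskip\noindent\emph{The distinguished entry.}
Put $\tau_i=1.05^{L-i}\tau$ for $1\le i\le L$, where $L=O(\log t_0)$ is chosen so that $0.8t_0<\tau_1\le0.84t_0$. For $n\in\cC_1$, let $t_*$ be the largest level in $(t_0,t_0+B_2]$ at which $n$ has type $J$. Let $t_i$ be the largest level with $\tau_i\le t_*-t_i\le1.01\tau_i$ at which $n$ has type $1$. If $\tau$ and $B_2=B_2(J)$ are large, then the $n$ for which one of these levels does not exist form a cell with negligible $\mu$. The values of $t_*,t_1,\dots,t_L$ divide the rest of $\cC_1$ into $\Lambda^{o(1)}$ cells $\cC$. We may discard those with $\mu(\cC)<\Lambda^{-1/2}$.

Cut $\cI$ into intervals $\cI_0$ of equal length $\eta$, and consider
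$$
\int_{\cG\cap\cI_0}\big(f_{\cA_B\cap\cC}-f^\flat_{\cA_B\cap\cC}\big)-\eta^{-1/6}\int_{\cI_0}f_{\cA_B\cap\cC\cap\cE(3\eta)} .
$$
By \eqref{eq:edge}, the sum of this over all $\cC$ and $\cI_0$ is $\gg1$ when $\eta$ is small. The sum of $\mu(\cC)\eta$ is $O(1)$. So for some pair the quantity is at least $c_0\mu(\cC)\eta$, where $c_0\gg1$.

Fix this pair. Put $\mu=\mu(\cC)$, $\cG_0=\cG\cap\cI_0$ and $f=\mu^{-1}f_{\cA_B\cap\cC}$. Then $f^\flat\ll1$, and so
\begin{equation}\label{eq:bias}
\int_{\cG_0}(f-f^\flat)\ge c_0\eta,\qquad\mu^{-1}\int_{\cI_0}f_{\cA_B\cap\cC\cap\cE(3\eta)}\ll\eta^{7/6}.
\end{equation}

\smallskip\noindent\emph{The cofactors.}
Put $t_{L+1}=t_*$, $P_i=\exp(e^{t_i-1})$ and $z=\exp(e^{t_*})$. Then $\Lambda\le\log z\ll_J\Lambda$, and
\begin{equation}\label{eq:levels}
0.15t_0\le t_1\le0.21t_0,\qquad0.04\tau_i\le t_i-t_{i-1}\le0.061\tau_i\quad(2\le i\le L).
\end{equation}
In particular each $P_i$ exceeds any fixed power of $\Lambda$.

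Let $\cU_0=\cS_B\cap\cC$. Obtain $\cU_i$ from $\cU_0$ by deleting the prime factors of levels $t_1,\dots,t_i$, and obtain $\cU_*$ from $\cU_L$ by deleting those of level $t_*$. These sets are $O(2^{L+J})$-admissible. Define
$$
f_i=\mu^{-1}\ell_{t_1}\cdots\ell_{t_i}f_{\cU_i},\qquad f_*=\mu^{-1}\ell_{t_1}\cdots\ell_{t_L}\frac{\ell_{t_*}^J}{J!}f_{\cU_*}.
$$
For independent random primes $p$ of level $t_i$ and $q_1,\dots,q_J$ of level $t_*$, stability gives the exact identities
\begin{equation}\label{eq:conv}
f_{i-1}(s)=\E f_i(s-\log p),\quad f_L(s)=\E\big(f_*(s-\log(q_1\cdots q_J));\ q_j\text{ distinct}\big).
\end{equation}
On any fixed interval $\cJ$ we have $f_0^\flat\ll1$ and $f_i^\flat,f_*^\flat\le\Lambda$. By \eqref{eq:conv}, the first bound implies
\begin{equation}\label{eq:mass}
\int_\cJ f_i\ll|\cJ|+e^{t_i}\qquad(1\le i\le L).
\end{equation}

Let $\cI_i=\cI_0-[0,e^{t_1}+\dots+e^{t_i}]$. Let $\sigma_i(s)$ be the probability that $s+\log(p_1\cdots p_i)\in\cI_0$, for independent random primes of levels $t_1,\dots,t_i$. Then $\sigma_i\ll e^{-t_i}$ by Chebyshev's bound, and $\int\sigma_if_i=\int_{\cI_0}f_0\ll1$.

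Finally, let $2\le i\le L+1$ and let $p$ have level $t_i$. Since $\tau$ is large, Proposition~\ref{prop:MR} applies to $\cU_{i-1}$ on $\cI_{i-1}$. It shows that for every measurable set $\cH$,
\begin{equation}\label{eq:spread}
\int_\cH\E_p(f_{i-1}1_{\cI_{i-1}})(s\pm\log p)\,ds\le\Lambda|\cH|+P_i^{-c/2}.
\end{equation}

\subsection{Amplifying the correlation}
Cut $\cI_0$ into equal intervals of length about $P_1^{-c/4}$. On each of them, let $\bar f$ be $\eps$ plus the mean of $f^\flat$. Put $\bar f=0$ outside $\cI_0$. Then $\eps\le\bar f\ll1$ on $\cI_0$, and Lemma~\ref{lem:reg} gives
\begin{equation}\label{eq:step}
\int_{\cI_0}|f^\flat+\eps-\bar f|\le P_1^{-c/17}.
\end{equation}
Define $\chi(s)=(\bar f(s),1_{\cG_0}(s))$.

We shall choose integers $r_1,\dots,r_L$. An \emph{$i$-sample} consists of $r_j$ independent random primes of level $t_j$ for each $j\le i$. Let $M_i$ be their product. Let $\cD_i$ be the set of all products of $r_j-1$ primes of level $t_j$ for each $j\le i$, with repetitions allowed.

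A set $\cG_i\subset\mathbb R$ depending on the $i$-sample is \emph{local} if, for each value of the sample, $1_{\cG_i}(s)$ is a function of the vector
$$
\big(\chi(s+\log(M_i/d))\big)_{d\in\cD_i}.
$$
This function may depend on anything other than $s$. We use the same word for functions of $s$, and for samples that are only partly drawn.

\begin{prop}\label{prop:amp}
There is a constant $c_1>0$, independent of $\tau$, $J$ and $t_0$, with the following property. There are integers $r_1\le e^{2t_1}$ and $r_i\le e^{5(t_i-t_{i-1})}$ $(2\le i\le L)$, and local sets $\cG_i\subset\cI_i$, such that
$$
|\cG_i|\le P_i^{-c_1}\qquad\text{and}\qquad\E\int_{\cG_i}\sigma_if_i\ge c_1\qquad(1\le i\le L).
$$
\end{prop}

\begin{proof}
\emph{The first level.} We use a multiplicative weights argument, as in the theory of gambling with side information. Write $P=P_1$, and let $p,q,p_1,p_2,\dots$ be independent random primes of level $t_1$. Put $\gamma=1+\sqrt\eps\,1_{\cG_0}$ and $w_0=1$, and define
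$$
D_j(v)=\E_qw_j(v-\log q),\qquad w_{j+1}(s)=w_j(s)\,h_j(s+\log p_{j+1}),
$$
where $h_j=\gamma\bar f/(D_j+\eps)$ on $\cI_0$ and $h_j=1$ elsewhere.

The functions $w_j$ are local, by induction. Indeed, suppose that $w_j$ uses the indices $d$. Then $w_{j+1}$ uses the indices $dp_{j+1}$ through $w_j$, the indices $dq$ through $D_j$, and the index $p_1\cdots p_j$ through $\gamma\bar f$.

We have $h_j\le H$ for some $H\asymp1/\eps$, so $\E w_j(s)\le(1+H\sigma_1(s))^j$. We can therefore choose $r=r_1\asymp_\eps(\log P)^2$ such that $\E w_j(s)\le P^{c/40}$ for all $j\le r$ and all $s$.

Let $\psi=(f+\eps)/\bar f-1$ on $\cI_0$, and $\psi=0$ elsewhere. Apply Proposition~\ref{prop:MR} on each interval where $\bar f$ is constant, and use \eqref{eq:step}. This gives $\int|\E_p\psi(s+\log p)|\,ds\le P^{-c/20}$. Hence
\begin{equation}\label{eq:psi}
\E\Big|\int\psi\,(D_j+\eps)\Big|\le2P^{-c/40}\qquad(j\le r).
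\end{equation}

Let $\cU^\circ$ be the set of $u\in\cU_1$ such that $pu\in\cA$ for every $p\in R_{t_1}$ with $\log(pu/x)$ within $\eta$ of $\cI_0$. Put $f^\circ=\mu^{-1}\ell_{t_1}f_{\cU^\circ}\le f_1$ and $\tilde f(v)=\E_pf^\circ(v-\log p)$. By \eqref{eq:swap} and \eqref{eq:bias}, we have $\tilde f\le f$ on $\cI_0$ and $\int_{\cI_0}(f-\tilde f)\ll\eta^{7/6}$.

Consider $\Phi_j=\int(f^\circ\log w_j-w_j+1)$. Given $p_1,\dots,p_j$, the expectation of $\Phi_{j+1}-\Phi_j$ is
$$
\int_{\cI_0}\big(\tilde f\log h_j-D_j(h_j-1)\big).
$$
Using $\log u\ge1-1/u$, we have on $\cI_0$
\begin{align*}
\tilde f\log h_j&\ge f\log\gamma+f-(1+\psi)(D_j+\eps)-(f-\tilde f)\log H,\\
-D_j(h_j-1)&\ge D_j-\gamma\bar f .
\end{align*}
Add these inequalities and use \eqref{eq:bias}, \eqref{eq:step} and \eqref{eq:psi}. For suitably small $\eps$, and then $\eta$, we obtain
$$
\E(\Phi_{j+1}-\Phi_j)\ge\big(c_0\sqrt\eps-O(\eps+\eta^{1/6}\log H)\big)\eta\ge S:=c_0\sqrt\eps\,\eta/2 .
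$$
Since $w_r=1$ outside $\cI_1$, it follows that $\E\int f^\circ\log w_r\ge rS-|\cI_1|$.

Let $\cH=\{w_r>P^{2c_1}\}$. The number $X(s)$ of $j\le r$ with $s+\log p_j\in\cI_0$ is binomial with mean $r\sigma_1(s)\ll\log P$. Also $\log w_r\le2c_1\log P+1_\cH X\log H$. Therefore, by \eqref{eq:mass},
$$
rS\le O\big(c_1(\log P)^2\big)+r\log H\cdot\E\int_\cH\sigma_1f_1+O_\eps\big((\log P)^{3/2}\big).
$$
So $\E\int_\cH\sigma_1f_1\ge3c_1$ if $c_1\le c/4$ is small enough.

Each step increases $\E\int_{\cI_1}w_j$ by at most $\int\gamma\bar f\ll1$, so $\E|\cH|\ll(\log P)^2P^{-2c_1}$. Put $\cG_1=\cH$ if $|\cH|\le P^{-c_1}$, and $\cG_1=\emptyset$ otherwise. Then $\E\int_{\cG_1}\sigma_1f_1\ge2c_1$.

\smallskip\noindent\emph{The later levels.}
Let $i\ge2$, fix the $(i-1)$-sample, and put $b=e^{t_i-t_{i-1}}$. We shall construct $\cG_i$ with
\begin{equation}\label{eq:loss}
\E\int_{\cG_i}\sigma_if_i\ge\int_{\cG_{i-1}}\sigma_{i-1}f_{i-1}-O(1/b).
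\end{equation}
By \eqref{eq:levels} these losses add up to less than $c_1$ when $\tau$ is large, so this will finish the proof.

Now $p$ and $q$ have level $t_i$. We draw $\lceil2b/c_1\rceil$ rounds of $\lceil b^3\rceil$ primes each, so that $r_i\le b^5\le\Lambda$. Put $\cH_0=\cI_i$. Given $\cH_j$, let
$$
D_j(v)=\pr_q(v-\log q\in\cH_j),\qquad\beta_j=\Lambda^4\big(|\cH_j|+P_i^{-c/2}\big).
$$
Let $\cH_{j+1}$ be the set of $s\in\cH_j$ such that some prime $p$ of round $j+1$ satisfies
$$
s+\log p\in\cG_{i-1}\qquad\text{and}\qquad D_j(s+\log p)\le\beta_j .
$$
For $j=0$ the condition $s+\log p\in\cG_{i-1}$ implies the others. So $\cH_1,\cH_2,\dots$ are local, by the same induction as before.

The expected measure of the set of $s\in\cH_j$ accepted by one given prime is $\int_{\cG_{i-1}}D_j1_{D_j\le\beta_j}\le\beta_j|\cG_{i-1}|$. Hence
$$
\E|\cH_{j+1}|\le P_{i-1}^{-c_1/2}\big(\E|\cH_j|+P_i^{-c/2}\big).
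$$
Since $P_{i-1}^b=P_i$, the final set $\cH$ has $\E|\cH|\le2P_i^{-c/2}$. Put $\cG_i=\cH$ if $|\cH|\le P_i^{-c_1}$, and $\cG_i=\emptyset$ otherwise. The second case has negligible probability.

Call $s$ \emph{rich} if $\pr_p(s+\log p\in\cG_{i-1})\ge b^{-2}$. By \eqref{eq:conv} and \eqref{eq:mass},
$$
\int_{\cG_{i-1}}\sigma_{i-1}f_{i-1}=\int f_i(s)\,\E_p(\sigma_{i-1}1_{\cG_{i-1}})(s+\log p)\,ds\le\int_{\rm rich}\sigma_if_i+O(1/b).
$$
A rich $s$ can fail to lie in $\cH$ in two ways. Some round may have no prime with $s+\log p\in\cG_{i-1}$, and this has probability at most $r_ie^{-b}$. Or some prime $p$, of round $j+1$ say, may have $s+\log p\in\cG_{i-1}$ and $D_j(s+\log p)>\beta_j$. By \eqref{eq:conv} and \eqref{eq:spread}, the expected integral of $\sigma_if_i$ over such $s$ is, for each prime, at most
$$
\E\Big(\beta_j^{-1}\int_{\cI_{i-1}}f_{i-1}D_j\Big)\le\Lambda^{-3}.
$$
Summing over the $r_i$ primes gives \eqref{eq:loss}.
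\end{proof}

\subsection{Predicting prime factors}
Let $q,q_0,\dots,q_J$ be independent random primes of level $t_*$. Put $Q=q_0\cdots q_J$ and $\theta=P_L^{-c_1/2}$. Given the $L$-sample, let
$$
\cH=\{y:\ \pr_q(y-\log q\in\cG_L)>\theta\},\qquad Z(y)=\#\{j:\ y-\log q_j\in\cG_L\}.
$$
Then $|\cH|\le\theta$, so $\int_\cH\E_q(f_L1_{\cG_L})(y-\log q)\,dy\le1$ by \eqref{eq:spread}. The probability that two of the $q_j$ coincide is $O(J^2/P_{L+1})$, which is negligible since $f_*^\flat\le\Lambda$. Hence \eqref{eq:conv} and Proposition~\ref{prop:amp} give
$$
\E\int_{y\notin\cH}f_*(y-\log Q)\frac{Z(y)}{J+1}\,dy\ge\E\int_{\cG_L}f_L-1\gg c_1e^{-1.01\tau}\log z .
$$
Now $Z(y)=0$ outside $\cI_L+[0,\log z]$. The integral of $\E f_*(y-\log Q)$ over this interval is $O(\log z)$, by \eqref{eq:conv} and \eqref{eq:mass}. So there is $c_2>0$, \emph{independent of $J$}, such that $\theta\le z^{-c_2}$ and
\begin{equation}\label{eq:top}
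\E\int f_*(y-\log Q)\,1\big(y\notin\cH,\ Z(y)\ge c_2J\big)\,dy\ge c_2\log z .
\end{equation}

A \emph{full sample} consists of the $L$-sample, the primes $q_0,\dots,q_J$, and $r'=\lceil\Lambda^{1/2}\rceil$ further independent random primes of level $t'$. Let $m$ be its product. It is squarefree except with probability at most $\Lambda^{-5}$. Each possible squarefree value occurs with probability $1/(\Sigma m)$, where
$$
\Sigma=\frac{\ell_{t'}^{r'}}{r'!}\cdot\frac{\ell_{t_*}^{J+1}}{(J+1)!}\cdot\prod_{i\le L}\frac{\ell_{t_i}^{r_i}}{r_i!}.
$$
Say that the full sample is \emph{predicted at $y$} if $y'=y-\log(m/Q)$ satisfies $y'\notin\cH$ and $Z(y')\ge c_2J$. For every $y$ this has probability at most $2^{J+1}\theta^{c_2J}$, by the definition of $\cH$.

Let $\cB(y)$ be the set of squarefree values $m$ such that a proportion at least $\Lambda^{-2}$ of the samples with product $m$ are predicted at $y$. Then
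\begin{equation}\label{eq:thin}
\sum_{m\in\cB(y)}\frac1m\le\Sigma\,z^{-c_2^2J/2}\qquad\text{for every }y.
\end{equation}

If a sample is predicted at $y$, then $y\in\cI_L+\log(q_jm/Q)$ for some $j$. By \eqref{eq:levels} we have $\log(m/Q)\le r'e^{t'}+\sum_ir_ie^{t_i}\le\log z$. Also $q_j>z^{1/e}$, and each sampled prime is much larger than the number of primes sampled. It follows that such $y$ lie in a fixed interval $\cJ$, of length $O(\log z)$, on which
$$
z^{1/4}\le W(y):=\Sigma e^y\le z^3 .
$$

Elements of $\cU_*$ have no prime factors of levels $t',t_1,\dots,t_L,t_*$. So \emph{the products $mu$ with $u\in\cU_*$ are distinct}. For a set $\cB$ of squarefree values of $m$, put $X_\cB(y)=\nu_{\cB\cdot\cU_*,I_1}(y)$. Then
$$
\sum_{m\in\cB}\frac{f_*(y-\log m)}{\Sigma m}\le\Lambda\frac{X_\cB(y)}{W(y)}.
$$
Translate $y$ by $\log(m/Q)$ in \eqref{eq:top}. Since $f_*^\flat\le\Lambda$, the predicted samples with $m\notin\cB(y)$ contribute $O(\Lambda^{-1}\log z)$. We conclude that
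\begin{equation}\label{eq:lower}
\int_\cJ\frac{X_{\cB(y)}(y)}{W(y)}\,dy\ge\frac{c_2}2 .
\end{equation}

\subsection{There are few predictions}
Let $\cD$ be the set of products of an element of $\cD_L$, one prime of level $t_*$, and $r'$ primes of level $t'$. Since $\cG_L$ is local, $\cB(y)$ is determined by the vector $(\chi(y-\log d))_{d\in\cD}$. Hence it is determined by the two vectors
$$
\big(\bar f(y-\log d)\big)_{d\in\cD}\qquad\text{and}\qquad\big(G(y-\log d)\big)_{d\in\cD}.
$$
The first takes at most $z^3$ values as $y$ varies, because $\#\cD\le z^2$ and $\bar f$ has at most $P_1$ steps.

A \emph{witness} at $y$ is a triple $(j,m',u)$ with $2\le j\le k$, $m'\in\cD\cdot\cP$, $u\in\cW_j$ and $\log(m'u/x)\in y+I_j/Y$. Its \emph{label} consists of $j$, $m'$ and the record of $u$. By the definition of $G$, the multiset of labels of the witnesses determines the second vector.

The point is that one witness serves many $d$, so there are few witnesses. For the values of $r$ and $t$ that occur here, $r^2$ is much smaller than $\min R_t$. So the products of $r$ primes of level $t$ have reciprocal sum at most $2\ell_t^r/r!$. Since $r_1\cdots r_L\le(\log z)^5$, we get
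$$
\sum_{m'\in\cD\cdot\cP}\frac1{m'}\le\Sigma\cdot O_J(1)\,2^{O(L)}\,\frac{r_1\cdots r_L}{r'^{40}}\le\Sigma\Lambda^{-14}.
$$

Consider a subinterval of $\cJ$ of length at most $1$, and let $W$ be the value of $W(y)$ at its left end. All integrals below are over this subinterval. By \eqref{eq:sieve}, the number of witnesses has integral $O(W\Lambda^{-14})$. So it exceeds $W\Lambda^{-4}$ only on an exceptional set of measure $O(\Lambda^{-10})$. If $\cB$ consists of all squarefree values of $m$, then \eqref{eq:sieve} gives $\int X_\cB^2\ll\Lambda^2W^2$. Thus the exceptional set contributes $O(W\Lambda^{-4})$ to $\int X_{\cB(y)}(y)\,dy$.

Put $K=\lceil W\Lambda^{-2}\rceil$. Outside the exceptional set, the number of possibilities for $\cB(y)$ is at most
$$
z^3\big(kz^32^\Lambda+1\big)^{W\Lambda^{-4}}\le e^K .
$$
Fix one possibility $\cB$. The set $\cU_*$ is $\Lambda$-admissible and $K\le W\le z^3$. So \eqref{eq:sieve} and \eqref{eq:thin} give
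$$
\int X_\cB(X_\cB-1)\cdots(X_\cB-K+1)\,dy\le\big((2K)^C\Lambda Wz^{-c_2^2J/2}\big)^K\le z^{-K},
$$
provided that $J$ is large in terms of $C$ and $c_2$. We may choose $J$ in this way because neither constant depends on $J$.

For every integer $X\ge0$ we have $X\le K+X(X-1)\cdots(X-K+1)$. Summing over the possibilities for $\cB$, we find that
$$
\int X_{\cB(y)}(y)\,dy\ll W\Lambda^{-4}+K+(e/z)^K\ll W\Lambda^{-2}.
$$
So the left side of \eqref{eq:lower} is $O(\Lambda^{-2}\log z)=O_J(1/\Lambda)$. This is a contradiction for large $t_0$, and Theorem~\ref{thm:corr} is proved. \qed

\section{From correlations to spacings}

\subsection{Proof of Theorem~\ref{thm:main}}
It suffices to show that every sequence of values of $N$ has a subsequence along which the conclusion holds.

By Lemma~\ref{lem:reg} and the Kolmogorov--Riesz theorem, we may assume that $e^sf^\flat_{\cA_B}(s)$ converges in $L^1[-A,0]$ for all positive integers $A$ and $B$. The limit $\rho_B$ is bounded on $[-A,0]$ and does not depend on the interval $I$. By Lemma~\ref{lem:trunc}, $\rho_B$ increases to a limit $\rho$ in $L^1[-A,0]$ as $B\to\infty$.

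We claim that for disjoint $I_1,\dots,I_k$ and every bounded measurable $\phi$,
$$
\int_{-A}^0\phi\prod_{j=1}^k\nu_{\cA_B,I_j}\,ds\to\int_{-A}^0\phi\,\rho_B^k\,ds\cdot\prod_{j=1}^k|I_j| .
$$
Since all moments are bounded, it is enough to treat the case where $e^s\phi(s)$ is a step function. Theorem~\ref{thm:corr} then lets us replace $\nu_{\cA_B,I_1}$ by $|I_1|e^sf^\flat_{\cA_B}$, and hence by $|I_1|\rho_B$. For $k=1$ this replacement is trivial. The claim follows by induction on $k$.

By Lemma~\ref{lem:sieve}, tuples of distinct entries two of which have logarithms within $\eps/Y$ of each other contribute $O_k(\eps)$. So all factorial moments converge to those of a Poisson process of intensity $\rho_B(s)$. Now apply the method of moments, and let $B\to\infty$ using Lemma~\ref{lem:trunc}. For $s$ uniform on any fixed subset of $[-A,0]$ of positive measure, the process
$$
\Pi_s=\{Y(\log(n/x)-s):\ n\in\cA\}
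$$
converges in distribution to a process that, given $s$, is Poisson of intensity $\rho(s)$. The means also converge, so the counts $\nu_{\cA,I}$ are uniformly integrable.

Next, for fixed large $\lambda$ the distance from $\nu_{\cA,[0,\lambda]}/\lambda$ to $\rho$ in $L^1[-A,0]$ is eventually $O(\lambda^{-1/2})$. Averaging over translates, we deduce that
\begin{equation}\label{eq:lln}
\nu_{\cA,[0,\lambda]}/\lambda\to\rho\ \text{ in }L^1[-A,0]\qquad\text{whenever }\lambda\to\infty,\ \lambda=o(Y).
\end{equation}

To sum over the entries $a_j>e^{-A}x$, we may sum over the points of $\Pi_s\cap[0,1]$ and integrate with respect to $Y\,ds$. By uniform integrability, sets of $s$ of measure $o(1)$ are negligible here, and we may pass to the limit. A Poisson process seen from one of its points has independent exponential gaps. So the numbers $\rho(s)Y\log(a_{j+i+1}/a_{j+i})$, for $1\le i\le k$, become independent and exponential with mean $1$.

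By \eqref{eq:lln}, with $\lambda$ running over the rational multiples of $h$, we also have
$$
\rho(s)\,Y\log(a_{j+i+h}/a_{j+i})/h\to1
$$
in probability. As $h=o(Y)$, all these ratios of entries tend to $1$, so the quotient of the two expressions is $(1+o(1))\Delta_{j+i}$. Finally let $A\to\infty$, using \eqref{eq:tail} and $M\gg\delta x$. \qed

\subsection{Proof of Corollary~\ref{cor}}
Part (i) follows from the proof above, since $1/(1+u)$ is the probability that one exponential variable exceeds $u$ times an independent copy.

For (ii), let $0<\theta<1$. Every $n\le\theta x$ with a divisor in $(\theta N,N]$ lies in $\cA$. By \cite[Theorem~2 and Corollary~2]{Ford}, such $n$ have density $\gg\delta$ in $((1-\eps)\theta x,\theta x]$ for every fixed $\eps\in(0,1)$. The constant is independent of $\eps$ and locally uniform in $\theta$. Hence $0<\rho(s)<\infty$ for almost all $s<0$. For fixed $\psi$, the limiting probability that the interval at $y=e^sx$ contains no entry is $\exp(-\psi e^{-s}\rho(s))$. This is positive, and it tends to $0$ as $\psi\to\infty$. \qed

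\end{document}
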